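\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,parskip,float}
\usepackage{algorithm,algpseudocode}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\err}{\operatorname{err}}

\title{A Faster Strongly Polynomial Algorithm\\ for Arctic Auctions and Linear Fisher Markets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute an exact equilibrium of an Arctic Auction, or quasi-linear Fisher market, deterministically in $O(n\log n\,(m+n\log n))$ time. Here $n$ is the number of buyers and goods, and $m$ is the number of positive utilities. The earlier strongly polynomial algorithm of Garg, Taherijam, and Vazirani takes $O(n^3(m+n\log n))$ time. Our bound is new even for the linear Fisher market, where it improves on the algorithms of Orlin and of V\'egh by a factor of $n$; for dense markets, $O(n^4\log n)$ becomes $O(n^3\log n)$.

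The algorithm needs no perturbation of the input, and it extends to stepwise seller costs and to spending constraints. Its running time matches Orlin's bound for the transportation problem, which we show reduces to the linear Fisher market.
\end{abstract}

\section{Introduction}

The main result of this paper is that an equilibrium of the Arctic Auction can be found with $O(n\log n)$ shortest-path computations, where $n$ counts the buyers and the goods. The Arctic Auction generalizes the linear Fisher market, in which buyers with fixed budgets and linear utilities purchase divisible goods, and prices must be set so that everything is sold. Equilibria of the Fisher market are described by the convex programs of Eisenberg and Gale~\cite{EG} and of Shmyrev~\cite{Shm}.

Devanur, Papadimitriou, Saberi, and Vazirani~\cite{DPSV} gave the first combinatorial polynomial algorithm for the Fisher market. Orlin~\cite{Orl10} gave the first strongly polynomial one, with running time $O(n^4\log n)$. V\'egh~\cite{Veg} obtained $O(n^4+n^2(m+n\log n)\log n)$, where $m$ is the number of positive utilities, and also handled spending constraint utilities. To our knowledge these strongly polynomial bounds have not been improved. Continuous methods give bounds that depend on the size of the numbers or on an accuracy parameter; see, e.g., \cite{Ye,TS}. Such bounds are incomparable with ours and can be smaller when the numbers are short.

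Klemperer~\cite{Kle} designed the Arctic Auction for the exchange of blocked accounts in Iceland. Its buyers may take back unspent money, which they value at par. Vazirani~\cite{Vaz25} gave a polynomial algorithm for it. Garg, Taherijam, and Vazirani~\cite{GTV} adapted Orlin's method to obtain a strongly polynomial algorithm with running time $O(n^3(m+n\log n))$. For a seller with stepwise increasing marginal costs, Garg, Lock, and Vazirani~\cite{GLV} gave a polynomial algorithm, and Baldwin, Klemperer, and Lock~\cite{BKL} gave a strongly polynomial one by reduction to~\cite{GTV}.

The algorithms of \cite{Orl10,Veg,GTV} run $O(n\log n)$ scaling phases, each with up to order $n$ augmentations. In addition, they call an expensive restart routine up to order $n$ times in order to skip useless scales. For uncapacitated minimum-cost flow, Orlin~\cite{Orl93} needs only $O(n\log n)$ augmentations altogether. He contracts arcs with large flow and observes that a node is idle until the scale comes close to its supply. In a market, however, the supply of a contracted node is its budget minus the price of its goods. This quantity moves with the prices, so a nearly balanced node can acquire a new imbalance in every phase. The right scale for a restart also cannot be read off from the supplies.

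Our first step is to state the problem in a form that is closed under contraction. In a \emph{price network}, each node $v$ has a potential $\pi_v$ and supplies $e_v-a_v\pi_v$ units of money. Refunds are flow into a root of potential one, and they need no further treatment. The underlying convex program is the familiar dual of Shmyrev's program; see~\cite{BDX,CDG}.

The second step bounds the work in a phase by a quantity that the algorithm never sees. Let $y_v^*$ be the net outflow of node $v$ \emph{at equilibrium}. With a two-sided tolerance of $\Delta/2$ at each node, we prove that a solution at scale $\Delta$ is within $\ell_1$-distance
\[
\sum_v\min\{\Delta,\,2|y_v^*|\}
\]
of $y^*$. We always augment along a steepest path, so that no net outflow changes direction within a phase. This monotonicity is known for successive shortest paths~\cite{EK} and for steepest descent on M-convex functions~\cite{MS}, and we prove the version we need. Together, the two facts charge only $O(\log n)$ augmentations to each node over its lifetime, as in~\cite{Orl93}.

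The third step is a restart routine that uses only $O(\log n)$ shortest-path computations. Finding the next useful scale is a relative of weighted $\ell_\infty$ isotonic regression~\cite{KRS,Sto}. An approximation within a polynomial factor is enough for us, and we obtain it deterministically by a divide-and-conquer in which all subproblems of one level share two shortest-path computations.

The resulting running time, for both the Arctic Auction and the linear Fisher market, is
\[
O\bigl(n\log n\,(m+n\log n)\bigr).
\]
This saves a factor of $n^2/\log n$ over~\cite{GTV} and a factor of at least $n$ over~\cite{Orl10,Veg}. The same bound holds with stepwise costs if each cost step is counted in $n$ and $m$. For spending constraint utilities with $m$ segments we obtain $O(m\log m\,(m+n\log n))$, compared with $O(mn^3+m^2(m+n\log n)\log m)$ in~\cite{Veg}.

Section~\ref{sec:prelim} introduces the markets and price networks. Section~\ref{sec:scaling} analyzes one scaling phase. Section~\ref{sec:strong} adds contraction and restarts, and proves the main theorem. Section~\ref{sec:ext} contains the extensions and the reduction from the transportation problem.

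\section{Preliminaries}\label{sec:prelim}

All input numbers are rational, and running time counts arithmetic operations and comparisons. An algorithm is \emph{strongly polynomial} if this count is polynomial in the number of input entries and all intermediate numbers have polynomial encoding length. For a vector $z$ and an index set $S$, we write $z(S):=\sum_{v\in S}z_v$.

\subsection{Arctic Auction and linear Fisher market}

We use the notation of~\cite{Orl10,GTV}. There is a set $B$ of buyers with budgets $e_i>0$ and a set $G$ of goods in unit supply. One unit of good $j$ is worth $U_{ij}\ge0$ to buyer $i$, and $U_{\max}$ is the largest utility. Each buyer and each good is involved in some positive utility. At prices $p>0$, the maximum bang-per-buck of buyer $i$ is $\alpha_i(p):=\max_jU_{ij}/p_j$. Her spending on good $j$ is $x_{ij}\ge0$, and her refund is $r_i\ge0$.

\begin{definition}[Arctic equilibrium]
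An \emph{Arctic equilibrium} is a triple $(p,x,r)$ with the following properties.
\begin{enumerate}
\item \textbf{Budgets:} $r_i+\sum_jx_{ij}=e_i$ for all $i\in B$.
\item \textbf{Clearing:} $\sum_ix_{ij}=p_j$ for all $j\in G$.
\item \textbf{Optimal spending:} $x_{ij}>0$ implies $U_{ij}/p_j=\alpha_i(p)\ge1$.
\item \textbf{Optimal refunds:} $r_i>0$ implies $\alpha_i(p)\le1$.
\end{enumerate}
\end{definition}

A \emph{linear Fisher equilibrium} is defined in the same way, with $r=0$ and without the requirement $\alpha_i(p)\ge1$. To compute one, scale the utilities by a common factor so that every positive utility exceeds $e(B)$. An Arctic equilibrium then has $p_j\le e(B)$ for all $j$. Hence $\alpha_i(p)>1$ for all $i$, and $r=0$.

\subsection{Price networks}

\begin{definition}[Price network]
A \emph{price network} $N$ is a strongly connected loopless digraph $(V,A)$ with a root $o$, a \emph{gain} $\gamma_{uv}>0$ on each arc, and a \emph{supply function}
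\[
f_v(t):=e_v-a_vt,\qquad a_v\ge0,
\]
at each node of $V^\circ:=V\setminus\{o\}$. The numbers $e_v$ may have either sign.

A \emph{potential} $\pi\in\mathbb R_{>0}^V$ is \emph{feasible} if $\pi_v\ge\gamma_{uv}\pi_u$ for every arc $(u,v)$, and \emph{normalized} if $\pi_o=1$. Arcs on which equality holds are \emph{tight}. We require that $N$ have a feasible potential.
\end{definition}

A \emph{flow} is any vector $x\in\mathbb R^A_{\ge0}$. Let $y_v(x)$ be the flow leaving $v$ minus the flow entering $v$. Gains constrain the potentials only; they do not multiply the flow. A potential is \emph{compatible} with $x$ if it is feasible and every arc with positive flow is tight.

\begin{definition}[State and equilibrium]
A \emph{state} is a pair $(\pi,x)$ in which $\pi$ is normalized and compatible with $x$. It is an \emph{equilibrium} if $y_v(x)=f_v(\pi_v)$ for all $v\in V^\circ$.
\end{definition}

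The gain $\gamma(P)$ of a path is the product of its arc gains. Let $\Gamma(u,v)$ be the maximum gain of a $u$--$v$ path, so that $\Gamma(v,v)=1$. Every normalized feasible potential satisfies $\Gamma(o,v)\le\pi_v\le1/\Gamma(v,o)$. Consequently
\begin{equation}\label{eq:box}
\frac1M<\pi_v<M\quad\forall v\in V,\qquad\text{where } M:=2\max_{w\in V}\max\Bigl\{\frac1{\Gamma(o,w)},\frac1{\Gamma(w,o)}\Bigr\}.
\end{equation}
Call a potential \emph{optimal} if, among normalized feasible potentials, it minimizes
\[
\Phi(\pi):=\sum_{v\in V^\circ}(a_v\pi_v-e_v\ln\pi_v).
\]

\begin{lemma}[Optimal potentials]\label{lem:kkt}
An optimal potential exists. A potential $\pi$ is optimal if and only if $(\pi,x)$ is an equilibrium for some $x$. Given an optimal $\pi$, one maximum-flow computation finds such an $x$.
\end{lemma}

\begin{proof}
In the variables $\ln\pi_v$, the function $\Phi$ is smooth and convex and the constraints are linear. The feasible region is nonempty, and it is compact by~\eqref{eq:box}. Hence a minimizer exists, and minimizers are characterized by the KKT conditions. With a multiplier $x_{uv}\ge0$ for each arc, complementary slackness says that $\pi$ is compatible with $x$, and stationarity says that $a_v\pi_v-e_v+y_v(x)=0$ on $V^\circ$. For fixed $\pi$, this asks for a flow on the tight arcs with prescribed net outflows.
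\end{proof}

Given an Arctic Auction, fix $K$ larger than $1$, $U_{\max}$, and all the ratios $\sum_jU_{ij}/e_i$. Its \emph{Arctic network} has node set $B\cup G\cup\{o\}$, with $f_i(t)=e_i$ for buyers and $f_j(t)=-t$ for goods. It has an arc $(i,j)$ of gain $U_{ij}$ whenever $U_{ij}>0$, and a refund arc $(i,o)$ of gain $1$ for each buyer. Auxiliary arcs $(o,i)$ and $(j,o)$ of gain $1/K$, for all $i\in B$ and $j\in G$, make it strongly connected. The potential equal to $U_{\max}$ on $G$ and to $1$ elsewhere is feasible.

\begin{proposition}[Reduction]\label{prop:reduction}
Let $(\pi,x)$ be an equilibrium of the Arctic network. Then the prices $p_j:=\pi_j$, the spending $x_{ij}$, and the refunds $r_i:=x_{io}$ form an Arctic equilibrium.
\end{proposition}

\begin{proof}
The refund arcs force $\pi_i\le1$ for all buyers. If $(j,o)$ were tight, then $p_j=K>U_{ij}\pi_i$ for all $i$, so no flow could enter $j$. This is impossible, since the net inflow of $j$ is $p_j>0$. Hence each good receives exactly $p_j$.

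If $(o,i)$ were tight, then $\pi_i=1/K$ and $r_i=0$. Buyer $i$ would send at least $e_i$ to goods with $p_j=U_{ij}/K$, giving $e_i\le\sum_jU_{ij}/K$. This contradicts the choice of $K$. Thus the auxiliary arcs carry no flow, and properties 1 and 2 hold.

Feasibility gives $U_{ij}/p_j\le1/\pi_i$, with equality if $x_{ij}>0$. It also gives $1/\pi_i\ge1$, with equality if $r_i>0$. Properties 3 and 4 follow.
\end{proof}

From here through Theorem~\ref{thm:main}, $n$ and $m$ denote the numbers of nodes and arcs of the input network. We assume that the input has no parallel arcs, so $n\le m\le n^2$. Contracted networks may have parallel arcs, but they never have more than $n$ nodes or $m$ arcs.

\subsection{Residual networks and closures}

Let $x$ be a flow that has a compatible potential. Its \emph{residual network} $N(x)$ consists of $A$ together with a backward arc $(v,u)$ of gain $1/\gamma_{uv}$ for each arc with $x_{uv}>0$. A potential is compatible with $x$ exactly when it is feasible for $N(x)$. Let $\Gamma_x(u,v)$ be the maximum gain of a $u$--$v$ path in $N(x)$.

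\begin{lemma}[Closures]\label{lem:closure}
For a nonzero vector $\ell\ge0$, the vector $\cl_x(\ell)_v:=\max_u\ell_u\Gamma_x(u,v)$ is the least potential $\pi\ge\ell$ compatible with $x$. For $h>0$, the vector $\mu_u:=\min_vh_v/\Gamma_x(u,v)$ is the greatest potential $\pi\le h$ compatible with $x$. Given any potential compatible with $x$, we can compute $\cl_x(\ell)$ with maximizing paths, or the vector $(\max_v\Gamma_x(u,v)\ell_v)_u$, in $O(m+n\log n)$ time.
\end{lemma}

\begin{proof}
No cycle of $N(x)$ has gain above one. So appending an arc to a path shows that both vectors are compatible with $x$. They are positive by strong connectivity. They are extremal because every compatible potential satisfies $\pi_v\ge\Gamma_x(u,v)\pi_u$.

Given a compatible $\pi$, multiply the gain of each residual arc $(u,v)$ by $\pi_u/\pi_v$. All gains are now at most one. Run Dijkstra's algorithm with Fibonacci heaps~\cite{FT} from the initial labels $\ell_u/\pi_u$, using products and maxima in place of sums and minima. The final labels are $\cl_x(\ell)_v/\pi_v$. For the last vector, reverse all arcs and use $1/\pi$.
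\end{proof}

We call either computation a \emph{closure computation}.

\section{A \texorpdfstring{$\Delta$}{Delta}-scaling algorithm for price networks}\label{sec:scaling}

For the analysis, fix an equilibrium $(\pi^*,x^*)$ and let $y^*:=y(x^*)$. The equilibrium need not be unique. We write $\|z\|:=\sum_{v\in V^\circ}|z_v|$.

\begin{definition}[$\Delta$-feasible and $\Delta$-optimal states]
A state $(\pi,x)$ is \emph{$\Delta$-feasible} if every arc flow is an integer multiple of $\Delta$. It is \emph{$\Delta$-optimal} if, in addition,
\[
|y_v(x)-f_v(\pi_v)|\le\Delta/2\qquad\forall v\in V^\circ.
\]
An arc is \emph{abundant} if it carries at least $n\Delta$ units of flow.
\end{definition}

\subsection{Proximity and abundant arcs}

\begin{lemma}[Level sets]\label{lem:level}
Let $(\pi,x)$ be a state and let $d:=y(x)-y^*$. Suppose that $S\subseteq V$ satisfies $\pi_u/\pi_u^*>\pi_v/\pi_v^*$ for all $u\in S$ and $v\notin S$. Then $d(S)$ is at least the total flow of $x$ on the arcs leaving $S$. In particular, $d(S)\ge0$.
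\end{lemma}

\begin{proof}
An arc $(v,u)$ entering $S$ has $\pi_u/\pi_v>\pi^*_u/\pi^*_v\ge\gamma_{vu}$, so $x$ vanishes on it. An arc $(u,v)$ leaving $S$ has $\pi_v^*/\pi^*_u>\pi_v/\pi_u\ge\gamma_{uv}$, so $x^*$ vanishes on it. Hence $d(S)$ equals the flow of $x$ out of $S$ plus the flow of $x^*$ into $S$.
\end{proof}

The next bound is the source of our savings: a node with small equilibrium outflow contributes little to the error, however large $e_v$ and $a_v$ may be.

\begin{lemma}[Proximity]\label{lem:prox}
Every $\Delta$-optimal state $(\pi,x)$ satisfies
\[
\|y(x)-y^*\|\le\sum_{v\in V^\circ}\min\{\Delta,\,2|y^*_v|\}.
\]
\end{lemma}

\begin{proof}
Let $y:=y(x)$, $d:=y-y^*$, and $\varepsilon_v:=\min\{\Delta/2,|y_v^*|\}$. Consider $v\in V^\circ$ with $\pi_v\ge\pi_v^*$. Since $f_v$ is nonincreasing,
\[
y_v\le f_v(\pi_v)+\Delta/2\le y_v^*+\Delta/2.
\]
If $|y^*_v|<\Delta/2$, this gives $y_v<\Delta$. As $y_v$ is a multiple of $\Delta$, we then have $y_v\le0$ and $d_v\le|y_v^*|$. In all cases, therefore, $d_v\le\varepsilon_v$. Symmetrically, $\pi_v\le\pi_v^*$ implies $d_v\ge-\varepsilon_v$.

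Let $S^+:=\{v:\pi_v>\pi_v^*\}$ and $S^-:=\{v:\pi_v<\pi_v^*\}$. Neither set contains the root. Lemma~\ref{lem:level} gives $d(S^+)\ge0$, so
\[
\sum_{v\in S^+}|d_v|=2\sum_{v\in S^+}\max\{d_v,0\}-d(S^+)\le2\varepsilon(S^+).
\]
Applying Lemma~\ref{lem:level} to $V\setminus S^-$ and using $d(V)=0$ gives $d(S^-)\le0$. In the same way, $\sum_{v\in S^-}|d_v|\le2\varepsilon(S^-)$. Every other node of $V^\circ$ has $|d_v|\le\varepsilon_v$. Summing proves the lemma.
\end{proof}

\begin{corollary}[Abundant arcs]\label{cor:abundant}
Let $(\pi,x)$ be $\Delta$-optimal.
\begin{enumerate}
\item Every abundant arc is tight for $\pi^*$.
\item Every $v\in V^\circ$ with $|y_v^*|\ge2mn\Delta$ is incident with an abundant arc.
\end{enumerate}
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:prox}, $d:=y(x)-y^*$ satisfies $\|d\|<n\Delta$. Suppose that $x_{uv}>0$ and that $(u,v)$ is not tight for $\pi^*$. Then $\pi_u/\pi_u^*>\pi_v/\pi^*_v$, so the arc leaves $S:=\{w:\pi_w/\pi_w^*\ge\pi_u/\pi_u^*\}$. Lemma~\ref{lem:level} gives $x_{uv}\le d(S)=-d(V\setminus S)$. One of these two sets avoids the root, so $x_{uv}\le\|d\|<n\Delta$. This proves part~1.

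For part~2, we have $|y_v(x)|\ge2mn\Delta-n\Delta\ge mn\Delta$, and at most $m$ arcs are incident with $v$.
\end{proof}

\subsection{The steepest price-and-augment step}

We translate the tolerance at each node into bounds on its potential. Take $M$ from~\eqref{eq:box}. Set $\phi_o\equiv1$, and for $v\in V^\circ$ set
\[
\phi_v(z):=\begin{cases}
\text{the median of } 1/M,\ (e_v-z)/a_v,\ M,&\text{if }a_v>0,\\
M,&\text{if }a_v=0\text{ and }z<e_v,\\
1/M,&\text{if }a_v=0\text{ and }z\ge e_v.
\end{cases}
\]
For $v\in V^\circ$, the function $\phi_v$ is nonincreasing. It equals $1/M$ for all sufficiently large $z$ and $M$ for all sufficiently negative $z$. Moreover, for $1/M<t<M$,
\begin{equation}\label{eq:phi}
t\ge\phi_v(z)\implies f_v(t)\le z,\qquad t\le\phi_v(z)\implies f_v(t)\ge z.
\end{equation}

\begin{algorithm}[H]
\caption{\textsc{Rebalance}$(\pi,x,\Delta)$}\label{alg:rebalance}
\begin{algorithmic}[1]
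\Require A $\Delta$-feasible state $(\pi,x)$
\State Compute $M$
\Loop
\State $\ell_w\gets\phi_w(y_w(x)+\Delta/2)$ and $h_w\gets\phi_w(y_w(x)-\Delta/2)$ for all $w\in V$
\State $\lambda\gets\cl_x(\ell)$
\State Choose $v$ maximizing $\lambda_v/h_v$, and let $\rho$ be the maximum
\If{$\rho\le1$} \Return $(\lambda,x)$ \EndIf
\State Choose $u$ and a simple $u$--$v$ path $P$ in $N(x)$ with $\lambda_v=\ell_u\gamma(P)$
\State Send $\Delta$ units of flow along $P$
\EndLoop
\end{algorithmic}
\end{algorithm}

Sending flow along a backward arc means decreasing the flow on the original arc. Flows stay nonnegative because they are multiples of $\Delta$. We call $u$ the \emph{source} and $v$ the \emph{sink} of the iteration. For the analysis only, let $\mu$ be the greatest potential compatible with $x$ that satisfies $\mu\le h$. Primes denote values in the next iteration.

\begin{lemma}[One augmentation]\label{lem:step}
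In an iteration with source $u$ and sink $v$, the following hold.
\begin{enumerate}
\item $\mu_u<\ell_u=\lambda_u$, $\ \mu_v=h_v<\lambda_v$, and $u\ne v$.
\item Both $\lambda$ and $\mu$ are compatible with $x'$.
\item $h'_u=\lambda_u$, $\ \ell'_v=\mu_v$, $\ \lambda'\le\lambda$, and $\mu'\ge\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\lambda_v\ge\lambda_u\gamma(P)\ge\ell_u\gamma(P)=\lambda_v$. Hence $\lambda_u=\ell_u$, and every arc of $P$ is tight for $\lambda$.

By the choice of $\rho$, the compatible potential $\lambda/\rho$ is at most $h$, so $\mu\ge\lambda/\rho$. At $v$ this gives $h_v\ge\mu_v\ge\lambda_v/\rho=h_v$. At $u$ it gives
\[
\lambda_u/\rho\le\mu_u\le\mu_v/\gamma(P)=\lambda_u/\rho.
\]
Thus $\mu_u=\ell_u/\rho<\ell_u$, and every arc of $P$ is tight for $\mu$. Since $\mu_u<\ell_u\le h_u$ while $\mu_v=h_v$, we have $u\neq v$. This proves part~1. Part~2 follows because flow changes only along $P$.

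The augmentation raises $y_u$ by $\Delta$, lowers $y_v$ by $\Delta$, and changes no other net outflow. Therefore
\[
h_u'=\ell_u,\qquad \ell_u'\le\ell_u,\qquad \ell_v'=h_v,\qquad h_v'\ge h_v,
\]
and all other bounds are unchanged. These relations also hold when $u$ or $v$ is the root. By part~1 they give $h'_u=\lambda_u$, $\ell'_v=\mu_v$, $\lambda\ge\ell'$, and $\mu\le h'$. Part~2 and Lemma~\ref{lem:closure} now yield $\lambda'\le\lambda$ and $\mu'\ge\mu$.
\end{proof}

\begin{lemma}[No change of direction]\label{lem:monotone}
Within one call of \textsc{Rebalance}, no node is both a source and a sink.
\end{lemma}

\begin{proof}
Immediately after an iteration with source $u$, we have $\lambda_u\le h_u$ by Lemma~\ref{lem:step}(3). This inequality survives every iteration in which $u$ is neither source nor sink, because $h_u$ is unchanged and $\lambda_u$ does not increase. While it holds, $u$ cannot be a sink. So a node that has been a source never becomes a sink.

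Likewise, after an iteration with sink $v$ we have $\ell_v\le\mu_v$. This inequality persists, and by Lemma~\ref{lem:step}(1) it prevents $v$ from being a source.
\end{proof}

\begin{proposition}[Cost of a phase]\label{prop:phase}
\textsc{Rebalance}$(\pi,x,\Delta)$ returns a $\Delta$-optimal state $(\widetilde\pi,\widetilde x)$ after at most $\|y(\widetilde x)-y(x)\|/\Delta$ augmentations. It uses one closure computation per augmentation, and three more.
\end{proposition}

\begin{proof}
Suppose that the procedure does not stop. Then some pair $(u,v)$ is the source and the sink infinitely often. By Lemma~\ref{lem:monotone}, $y_u\to\infty$ and $y_v\to-\infty$. So eventually $u=o$ or $\ell_u=1/M$, and $v=o$ or $h_v=M$. In such an iteration, \eqref{eq:box} shows that $\bar\pi:=\lambda/\lambda_o$ satisfies $\ell_u\le\bar\pi_u$ and $\bar\pi_v\le h_v$. Then
\[
\lambda_v=\ell_u\gamma(P)\le\bar\pi_u\gamma(P)\le\bar\pi_v\le h_v,
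\]
contradicting $\rho>1$.

At termination $\ell\le\lambda\le h$. Hence $\lambda_o=1$, and $\Delta$-optimality follows from \eqref{eq:box} and~\eqref{eq:phi}. Each augmentation changes the net outflow of some node of $V^\circ$ by $\Delta$, and by Lemma~\ref{lem:monotone} these changes never cancel. This gives the bound on augmentations.

Computing $M$ takes two closure computations, and each iteration takes one. The compatible potential required by Lemma~\ref{lem:closure} is initially $\pi$, and afterwards the previous $\lambda$.
\end{proof}

\section{A strongly polynomial algorithm}\label{sec:strong}

We now combine scaling phases with two operations. Contraction removes abundant arcs, and a restart skips the scales at which the zero flow is already good enough.

\subsection{Contracting abundant arcs}

Let $(\pi,x)$ be $\Delta$-optimal, and consider the connected components formed by the abundant arcs, ignoring directions. Choose a representative in each component, taking $o$ whenever possible. For a node $v$ whose component has representative $w$, put $\kappa_v:=\pi_v/\pi_w$.

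\begin{definition}[Contracted network]
The nodes of the \emph{contracted network} $N'$ are the components, and its root is the component of $o$. Every other component $H$ has
\[
e_H:=\sum_{v\in H}e_v,\qquad a_H:=\sum_{v\in H}a_v\kappa_v.
\]
An arc $(u,v)$ between different components is kept, with gain $\gamma_{uv}\kappa_u/\kappa_v$. The other arcs are deleted. A state of $N$ is \emph{restricted} to $N'$ by keeping the potentials of the representatives and the flows on the surviving arcs. The \emph{lift} of a potential $\pi'$ of $N'$ assigns $\kappa_v\pi'_H$ to each $v\in H$.
\end{definition}

\begin{lemma}[Safe contraction]\label{lem:contract}
$N'$ is a price network. The restriction of $(\pi,x)$ is a $\Delta$-feasible state, and the restriction of $(\pi^*,x^*)$ is an equilibrium. For both flows, the net outflow of a component is the sum of the net outflows of its members. Every optimal potential of $N'$ lifts to an optimal potential of $N$.
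\end{lemma}

\begin{proof}
Abundant arcs are tight for $\pi$, and by Corollary~\ref{cor:abundant} also for $\pi^*$. So each of these potentials is the lift of its own restriction. A surviving arc is feasible, or tight, for a potential of $N'$ exactly when it is so for the lift. A deleted arc is feasible for every lift, because it is feasible for $\pi$.

Contraction preserves strong connectivity, net outflows add up, and $f_H(t)=\sum_{v\in H}f_v(\kappa_vt)$. This proves all but the last assertion. For that one, note that lifting a normalized potential changes the objective $\Phi$ by an additive constant. Since the optimal potential $\pi^*$ is a lift, the lift of any optimal potential of $N'$ is optimal.
\end{proof}

After each contraction, we take the restriction of $(\pi^*,x^*)$ as the fixed equilibrium.

\subsection{The algorithm and the main theorem}

For a normalized feasible potential $\pi$ of the current network, define
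\[
\err(\pi):=\max_{v\in V^\circ}|f_v(\pi_v)|,\qquad\delta:=\min_\pi\err(\pi),
\]
where an empty maximum is zero. The minimum exists by compactness. Taking $\pi=\pi^*$ shows that
\begin{equation}\label{eq:delta}
\delta\le\max_{v\in V^\circ}|y_v^*|.
\end{equation}
If $\err(\pi)=0$, then $(\pi,0)$ is an equilibrium. Otherwise $(\pi,0)$ is $2\err(\pi)$-optimal.

\begin{theorem}[Restart lemma]\label{thm:restart}
Given a feasible potential, the procedure \textsc{Restart}$(N)$ returns a normalized feasible potential $\widehat\pi$ with $\err(\widehat\pi)\le14n^2\delta$. It uses $O(\log n)$ closure computations and $O(m\log n)$ further operations. Its output depends only on $N$, and its numbers have size polynomial in the size of its input.
\end{theorem}

The procedure is described and analyzed in Sections~\ref{sec:restart} and~\ref{sec:restartproof}.

\begin{algorithm}[H]
\caption{\textsc{ScaleAndContract}$(N)$}\label{alg:main}
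\begin{algorithmic}[1]
\State $\pi\gets\Gamma(o,\cdot)$, computed by the Bellman--Ford algorithm; $x\gets0$; $\Delta\gets\infty$
\State $\widehat\pi\gets\textsc{Restart}(N)$
\While{$\err(\widehat\pi)>0$}
\If{$2\err(\widehat\pi)\le\Delta$}
\State $(\pi,x,\Delta)\gets(\widehat\pi,0,2\err(\widehat\pi))$\Comment{reset}
\EndIf
\Repeat
\State $\Delta\gets\Delta/2$; $(\pi,x)\gets\textsc{Rebalance}(\pi,x,\Delta)$\Comment{one phase}
\Until{some arc is abundant}
\State Replace $N$ by the contracted network and $(\pi,x)$ by its restriction
\State $\widehat\pi\gets\textsc{Restart}(N)$
\EndWhile
\State Lift $\widehat\pi$ to the input network and compute a flow as in Lemma~\ref{lem:kkt}
\end{algorithmic}
\end{algorithm}

\begin{theorem}[Equilibria of price networks]\label{thm:main}
Algorithm~\ref{alg:main} is strongly polynomial and finds an equilibrium using $O(n\log n)$ closure computations and $O(nm\log n)$ further operations. Its running time is
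\[
O\bigl(n\log n\,(m+n\log n)\bigr).
\]
\end{theorem}

\begin{proof}
Every phase receives a $\Delta$-feasible state, because this property is preserved by halving, resets, and contraction. On exit from the while-loop, $(\widehat\pi,0)$ is an equilibrium of the current network. By Lemmas~\ref{lem:kkt} and~\ref{lem:contract}, the output is then an equilibrium of the input network.

\emph{Number of phases.}
On entry to the repeat-loop, Theorem~\ref{thm:restart} and~\eqref{eq:delta} give
\[
0<\Delta\le2\err(\widehat\pi)\le28n^2\max_{v\in V^\circ}|y_v^*|.
\]
By Corollary~\ref{cor:abundant}(2), an abundant arc appears within $\lceil\log_2(56mn^3)\rceil=O(\log n)$ phases. Each contraction reduces the number of nodes, and $\err(\widehat\pi)=0$ if only the root remains. Hence there are at most $n$ calls of \textsc{Restart} and $O(n\log n)$ phases.

\emph{Number of augmentations.}
Let phase $k$ have scale $\Delta_k$, and let $V_k^\circ$ be the set of non-root nodes of its network. Put $W_0:=0$ and
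\[
W_k:=\sum_{v\in V_k^\circ}\min\Bigl\{1,\frac{2|y_v^*|}{\Delta_k}\Bigr\}.
\]
By Lemma~\ref{lem:prox}, the phase ends with $\|y(x)-y^*\|\le\Delta_kW_k$.

If the phase directly follows a reset, it starts from a $2\Delta_k$-optimal state. Lemma~\ref{lem:prox} then bounds the initial value of $\|y(x)-y^*\|$ by $2\Delta_kW_k$. Otherwise it starts from the final flow of phase $k-1$, possibly restricted. By Lemma~\ref{lem:contract} and the triangle inequality, restriction does not increase $\|y(x)-y^*\|$. In this case the initial value is at most $\Delta_{k-1}W_{k-1}=2\Delta_kW_{k-1}$.

By Proposition~\ref{prop:phase}, phase $k$ therefore performs at most $3W_k+2W_{k-1}$ augmentations. The total over all phases is at most $5\sum_kW_k$.

We bound this sum node by node. Viewed as sets of input nodes, the nodes that ever exist form a laminar family, so there are fewer than $2n$ of them. Fix a non-root node $v$. The value $y_v^*$ is constant while $v$ exists, and $\Delta_{k+1}\le\Delta_k/2$ for all $k$. The phases during the life of $v$ are of three kinds.
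\begin{enumerate}
\item If $\Delta_k>2|y_v^*|$, then $v$ contributes $2|y_v^*|/\Delta_k<1$. These contributions are dominated by a geometric series and total at most $2$.
\item At most $\log_2(4mn)+1$ phases have $|y_v^*|/(2mn)<\Delta_k\le2|y_v^*|$. Each contributes $1$.
\item If $\Delta_k\le|y_v^*|/(2mn)$, then $v$ is merged with another node at the end of the phase, by Corollary~\ref{cor:abundant}(2). This happens at most once and contributes $1$.
\end{enumerate}
Thus $\sum_kW_k=O(n\log n)$.

\emph{Running time.}
Phases and restarts together use $O(n\log n)$ closure computations. The remaining work is $O(m)$ per augmentation, phase, or contraction, and $O(m\log n)$ per restart. Bellman--Ford takes $O(nm)$ time, and the final maximum flow takes $O(nm\log n)$ time~\cite{ST}. Lemma~\ref{lem:closure} gives the stated bound.

\emph{Size of the numbers.}
All contracted arcs are tight for $\pi^*$. So the accumulated multiplier $\kappa_v$ of an input node is a product of input gains and their reciprocals along a simple undirected path of contracted arcs. Hence the data, the path gains, and the number $M$ of every contracted network have polynomial size, and so does every output of \textsc{Restart}.

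Each scale is the scale of the last reset divided by $2^k$, with $k=O(n\log n)$. Each arc flow is a signed sum of $O(n\log n)$ such scales. The bounds $\ell$ and $h$ consequently have polynomial size. Each closure entry is one such bound times one path gain, and it does not depend on the potential used to compute it. Finally, the maximum-flow computation only adds and subtracts numbers of polynomial size.
\end{proof}

\begin{corollary}[Arctic Auction and linear Fisher market]\label{cor:main}
Let $n=|B|+|G|$, and let $m$ be the number of positive utilities. An Arctic equilibrium, or a linear Fisher equilibrium, can be computed by a deterministic strongly polynomial algorithm in $O(n\log n\,(m+n\log n))$ time.
\end{corollary}

\begin{proof}
The Arctic network has $n+1$ nodes and $O(m)$ arcs. Apply Theorem~\ref{thm:main} and Proposition~\ref{prop:reduction}, after scaling the utilities in the Fisher case.
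\end{proof}

\subsection{The \texorpdfstring{\textsc{Restart}}{Restart} subroutine}\label{sec:restart}

All closures in this subroutine are taken with respect to the zero flow. Set
\[
L:=\lceil\log_2n\rceil,\qquad C:=4\cdot3^L\le12n^2.
\]
For the analysis, fix a normalized feasible potential $\pi^\delta$ with $\err(\pi^\delta)=\delta$. We cannot read off $\delta$, but we can compare it with any given number.

\begin{lemma}[Threshold test]\label{lem:test}
For $t>0$, one closure computation decides whether $\delta\le t$.
\end{lemma}

\begin{proof}
Let $\ell_o:=1$. For $v\in V^\circ$, let $\ell_v:=\max\{0,(e_v-t)/a_v\}$ if $a_v>0$, and $\ell_v:=0$ otherwise. Put $\lambda:=\cl_0(\ell)$. We claim that $\delta\le t$ if and only if $\lambda_o=1$ and $\err(\lambda)\le t$. The ``if'' direction is the definition of $\delta$.

Suppose that $\delta\le t$. Then $\pi^\delta\ge\ell$, so $\ell\le\lambda\le\pi^\delta$. Hence $\lambda_o=1$ and $f_v(\lambda_v)\ge f_v(\pi_v^\delta)\ge-t$. We also have $f_v(\lambda_v)\le t$. For $a_v>0$ this follows from $\lambda_v\ge\ell_v$, and for $a_v=0$ it holds because $f_v$ is constant.
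\end{proof}

\begin{definition}[Stiff nodes]
A node $v\in V^\circ$ is \emph{stiff} if $e_v>0$ and $e_v\ge C\delta$. Its \emph{target} is $z_v:=e_v/a_v$, and its \emph{slack} is $\sigma_v:=1/e_v$. The root is also stiff, with $z_o:=1$ and $\sigma_o:=0$. The set of stiff nodes is $Z$.
\end{definition}

Targets are well defined: if $a_v=0$, then $|e_v|\le\delta$, so $v$ is not stiff. For stiff $v\in V^\circ$ we have $f_v(\pi_v)=e_v(1-\pi_v/z_v)$. It follows that
\begin{equation}\label{eq:stiff}
|1-\pi^\delta_v/z_v|\le\delta\sigma_v\le1/C\le1/2\qquad\forall v\in Z.
\end{equation}
For $u,v\in Z$, the conflict between their targets is measured by
\[
R(u,v):=\max\Bigl\{\Gamma(u,v)\frac{z_u}{z_v},\ \Gamma(v,u)\frac{z_v}{z_u}\Bigr\}.
\]
We say that $t\ge0$ \emph{covers} the pair $\{u,v\}$ if $R(u,v)\le1+t\max\{\sigma_u,\sigma_v\}$.

\begin{lemma}[Covering all pairs]\label{lem:cover}
The number $4\delta$ covers every pair of stiff nodes.
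\end{lemma}

\begin{proof}
Let $\sigma:=\max\{\sigma_u,\sigma_v\}$. Feasibility gives $\Gamma(u,v)\le\pi^\delta_v/\pi^\delta_u$. By~\eqref{eq:stiff},
\[
\Gamma(u,v)\frac{z_u}{z_v}\le\frac{1+\delta\sigma}{1-\delta\sigma}\le1+4\delta\sigma.
\]
The same bound holds with $u$ and $v$ exchanged.
\end{proof}

The subroutine looks for a small number that covers all pairs. It sorts $Z$ by slack and halves the list repeatedly, covering each pair in the round that separates it. All blocks of a round are handled at once. They do not interfere with each other, because pairs in different blocks are already covered.

\begin{algorithm}[H]
\caption{\textsc{Restart}$(N)$}\label{alg:restart}
\begin{algorithmic}[1]
\State Find $Z$ by binary search over the sorted positive values $e_v/C$, using Lemma~\ref{lem:test}
\State Sort $Z$ by nondecreasing slack; this list is the only \emph{block}
\State $t\gets0$
\For{$L$ rounds}
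\State Split each block, of size $b$, into its first $\lceil b/2\rceil$ nodes (\emph{front}) and the rest (\emph{back})
\State Let $F$ be the union of the fronts
\State $\psi_v\gets\max_{u\in F}R(u,v)/(1+t\sigma_u)$ for each $v\in Z\setminus F$
\State $\tau\gets$ the maximum of $t$ and all the values $(\psi_v-1)/\sigma_v$ with $v\in Z\setminus F$
\State $t\gets3\tau$; the nonempty fronts and backs become the new blocks
\EndFor
\State $\ell_u\gets z_u/(1+t\sigma_u)$ for $u\in Z$, and $\ell_u\gets0$ for $u\notin Z$
\State \Return $\cl_0(\ell)$
\end{algorithmic}
\end{algorithm}

The root comes first in the list and is always in $F$, so $\sigma_v>0$ for $v\in Z\setminus F$.

\begin{lemma}[Restart invariants]\label{lem:invariants}
After $k$ rounds, $t\le4\cdot3^k\delta$, and $t$ covers every pair of nodes that lie in different blocks.
\end{lemma}

\begin{proof}
Both statements hold for $k=0$. Assume them for some $k<L$, and consider the next round, with $t$ denoting the value at its start. Let $u\in F$ and $v\in Z\setminus F$. If they lie in different blocks at the start of the round, then
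\[
R(u,v)\le1+t\max\{\sigma_u,\sigma_v\}\le(1+t\sigma_u)(1+t\sigma_v).
\]
If they lie in the same block, then $\sigma_u\le\sigma_v$, and Lemma~\ref{lem:cover} gives $R(u,v)\le1+4\delta\sigma_v$. Therefore $\psi_v\le1+\max\{t,4\delta\}\sigma_v$, and $\tau\le4\cdot3^k\delta$. This proves the bound on the new value $3\tau$.

Pairs that were covered remain covered, since $3\tau\ge t$. A newly separated pair consists of a front node $u$ and a back node $v$ of the same block. For such a pair we have $\sigma_u\le\sigma_v$ and $\tau\sigma_v\le C\delta/e_v\le1$. Hence
\[
R(u,v)\le(1+t\sigma_u)\psi_v\le(1+\tau\sigma_v)^2\le1+3\tau\sigma_v,
\]
so $3\tau$ covers it.
\end{proof}

\subsection{Proof of the restart lemma}\label{sec:restartproof}

\begin{proof}[Proof of Theorem~\ref{thm:restart}]
After $L$ rounds all blocks are singletons. By Lemma~\ref{lem:invariants}, the final value $t\le C\delta$ covers all pairs. Let $\widehat\pi=\cl_0(\ell)$ be the output, which is feasible by Lemma~\ref{lem:closure}.

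\emph{Stiff nodes.}
For $u,v\in Z$ we have $\Gamma(u,v)z_u/z_v\le(1+t\sigma_u)(1+t\sigma_v)$, that is, $\ell_u\Gamma(u,v)\le z_v(1+t\sigma_v)$. Thus
\[
z_v(1-t\sigma_v)\le\ell_v\le\widehat\pi_v\le z_v(1+t\sigma_v)\qquad\forall v\in Z.
\]
At the root this gives $\widehat\pi_o=1$. At every other stiff node it gives $|f_v(\widehat\pi_v)|\le t\le C\delta$.

\emph{Other nodes.}
By~\eqref{eq:stiff}, $2\pi^\delta_u\ge z_u\ge\ell_u$ for all $u\in Z$. Since $2\pi^\delta$ is feasible, Lemma~\ref{lem:closure} gives $\widehat\pi\le2\pi^\delta$. A node $v\notin Z$ has $e_v\le C\delta$, and so
\[
C\delta\ge e_v\ge f_v(\widehat\pi_v)\ge e_v-2a_v\pi_v^\delta=2f_v(\pi_v^\delta)-e_v\ge-(C+2)\delta.
\]
Altogether, $\err(\widehat\pi)\le(C+2)\delta\le14n^2\delta$.

\emph{Running time.}
The binary search takes $O(\log n)$ closure computations. Each round takes two, because
\[
\psi_v=\max\left\{\frac1{z_v}\max_{u\in F}\frac{z_u}{1+t\sigma_u}\,\Gamma(u,v),\ \ z_v\max_{u\in F}\Gamma(v,u)\,\frac1{z_u(1+t\sigma_u)}\right\}.
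\]
The remaining work, including sorting, is $O(m\log n)$. The given feasible potential is used only to compute closures, so it does not affect the output. Each round applies to $t$ a fractional linear map whose coefficients have polynomial size. All numbers therefore have polynomial size.
\end{proof}

\section{Extensions and a comparison with transportation}\label{sec:ext}

\subsection{Seller costs and spending constraints}

We treat the two extensions together. Each buyer has a nonempty set of \emph{segments}. Segment $s$ lets her spend up to a cap $b_s\in(0,\infty]$ on a good $j(s)$, at utility $U_s>0$ per unit of the good. Each good occurs in some segment and has a nonempty set of \emph{tranches}. Tranche $k$ offers a finite quantity $q_k>0$ at unit cost $c_k\ge0$.

\begin{definition}[Equilibrium with costs and caps]
An equilibrium consists of prices $p>0$, spending $x_s\in[0,b_s]$, refunds $r_i\ge0$, and sales $z_k\in[0,q_k]$ with the following properties.
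\begin{enumerate}
\item Each buyer maximizes $r_i+\sum_sU_sx_s/p_{j(s)}$ subject to these bounds and $r_i+\sum_sx_s=e_i$, where the sums range over her segments.
\item A tranche $k$ of good $j$ has $z_k=q_k$ if $p_j>c_k$, and $z_k=0$ if $p_j<c_k$.
\item The total spending on each good $j$ is $p_j$ times the total sales of its tranches.
\end{enumerate}
\end{definition}

\begin{theorem}[Costs and caps]\label{thm:ext}
Let $n$ count the buyers, goods, and tranches. Let $m$ count the segments and tranches, and let $m_c$ count the segments with finite caps. An equilibrium can be computed in strongly polynomial time
\[
O\bigl((n+m_c)\log(n+m_c)\,(m+n\log n)\bigr).
\]
\end{theorem}

\begin{proof}
Among the uncapped segments of one buyer for one good, keep only one of highest utility. Let $Q:=\sum_kq_k$. Choose $K$ larger than $1$, $U_{\max}$, every $c_k$, and every ratio $QU_{\max}/e_i$ and $QU_{\max}/b_s$. Build the following network.
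\begin{itemize}
\item A buyer $i$ has constant supply $e_i-\sum b_s$, where the sum is over her capped segments, and an arc $(i,o)$ of gain $1$.
\item An uncapped segment $s$ of buyer $i$ is an arc $(i,j(s))$ of gain $U_s$. A capped one is a node with constant supply $b_s$, an arc $(s,j(s))$ of gain $U_s$, and an arc $(s,i)$ of gain $1$.
\item A good has supply zero. A tranche $k$ of good $j$ is a node with $f_k(t)=-q_kt$ and an arc $(j,k)$ of gain $1$. If $c_k>0$, it also has an arc $(o,k)$ of gain $c_k$. This arc plays the role of the buyback bid of~\cite{BKL}.
\item The auxiliary arcs are $(o,i)$ and $(k,o)$, of gain $1/K$, and $(o,s)$, of gain $1/(2K)$.
\end{itemize}
The network is strongly connected. A feasible potential is $U_{\max}$ on goods, $\max\{U_{\max},c_k\}$ on tranches, and $1$ elsewhere. Take an equilibrium $(\pi,x)$ of the network. Let $p_j:=\pi_j$, $r_i:=x_{io}$, and $z_k:=x_{jk}/p_j$, and let $x_s$ be the flow that segment $s$ sends to its good. Note that $\pi_s\le\pi_i\le1$ for each capped segment $s$ of buyer $i$.

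\emph{The auxiliary arcs are not tight.}
If $(k,o)$ were tight, then $\pi_k=K>c_k$. The positive inflow of $k$ would come from its good $j$, so $p_j=K$. But flow can enter $j$ only if $p_j\le U_{\max}$, a contradiction. Hence each tranche receives exactly $q_k\pi_k$. If $x_{jk}>0$, then $\pi_k=p_j$, so $z_k\le q_k$. It follows that the goods of price at most $U_{\max}/K$ receive at most $QU_{\max}/K$ in total. This is less than every budget and every cap.

If $(o,s)$ were tight, then $\pi_s=1/(2K)<\pi_i$. So $s$ would send at least $b_s$ to such a cheap good, which is impossible. Thus $x_s+x_{si}=b_s$ for each capped segment, and the balance at buyer $i$ reads $r_i+\sum_sx_s=e_i+x_{oi}$. If $(o,i)$ were tight, then $\pi_i=1/K$ and $r_i=0$. Buyer $i$ would spend at least $e_i$ on cheap goods, which is again impossible.

\emph{The equilibrium conditions hold.}
Compatibility shows that $x_s>0$ implies $U_s/p_{j(s)}\ge1/\pi_i$, and that $x_s<b_s$ implies $U_s/p_{j(s)}\le1/\pi_i$. Also $1/\pi_i\ge1$, with equality if $r_i>0$. These are the optimality conditions of the buyer's linear program, with multiplier $1/\pi_i$.

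If $z_k>0$, then $p_j=\pi_k\ge c_k$. If $p_j>c_k$, then $\pi_k>c_k$, so all the inflow of $k$ comes from $j$ and $z_k=q_k$. Property~3 is the balance at good $j$.

\emph{Running time.}
The network has $O(n+m_c)$ nodes and $O(m)$ arcs. By Theorem~\ref{thm:main}, it suffices to compute closures in $O(m+n\log n)$ time, which we do with a device from~\cite{Orl93}. In any contracted network, the nodes that consist of a single segment are pairwise nonadjacent and have three incident arcs each. There are at most $n+1$ other nodes. Bypass each single-segment node by joining its entering and leaving residual arcs in pairs, and pass its initial label to its out-neighbors. Run Dijkstra's algorithm on the remaining nodes. Then recover the bypassed labels from their in-neighbors. A maximizing walk can be made simple by deleting cycles.
\end{proof}

With no finite caps, this is the Arctic Auction with costs of~\cite{GLV,BKL}, and the time is $O(n\log n\,(m+n\log n))$.

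For the Fisher market with spending constraint utilities~\cite{Vaz10}, give each good one tranche of quantity $1$ and cost $0$. As usual in that model, each buyer's caps sum to at least her budget. After scaling the utilities to exceed $e(B)$, every segment is strictly better than a refund, so all refunds vanish. The time is $O(m\log m\,(m+n\log n))$.

\subsection{The transportation problem}

The following observation shows what a further improvement would entail.

\begin{proposition}[Reduction from transportation]\label{prop:transport}
Consider a feasible transportation problem on a bipartite graph with $n$ nodes and $m$ edges. Let it have positive integer supplies $(e_i)_{i\in B}$, positive integer demands $(d_j)_{j\in G}$, and nonnegative integer costs $c_{ij}$. It can be solved with one linear Fisher equilibrium computation on the same graph, one maximum-flow computation, and $O(m)$ further operations.
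\end{proposition}

\begin{proof}
Let $T:=e(B)=d(G)$, let $\bar c:=\max\{1,\max c_{ij}\}$, and put $\varepsilon:=1/(4n\bar c^2T)$. Give buyer $i$ the budget $e_i$, and set $U_{ij}:=d_j/(1+\varepsilon c_{ij})$ on the edges. Let $(p,x)$ be a Fisher equilibrium and let $w_j:=p_j/d_j$. Buyer $i$ spends only on neighbors $j$ that minimize $(1+\varepsilon c_{ij})w_j$.

Suppose that $G$ splits into nonempty sets $G_1,G_2$ with $\min_{G_2}w>(1+\varepsilon\bar c)\max_{G_1}w$. Then the neighbors of $G_1$ spend all their money on $G_1$, so feasibility gives $p(G_1)\ge d(G_1)$. Hence $w>1$ on $G_2$ and $p(G)>T$, contradicting $p(G)=e(B)$. There is thus no such split, and
\[
\max w/\min w\le(1+\varepsilon\bar c)^n\le1+2n\varepsilon\bar c.
\]
Since $\min w\le1\le\max w$, we obtain $\sum_j|p_j-d_j|\le2n\varepsilon\bar cT<1$.

For $S\subseteq B$, let $J(S)$ be the set of goods on which $S$ spends. Then $e(S)\le p(J(S))<d(J(S))+1$, and integrality gives $e(S)\le d(J(S))$. By the max-flow min-cut theorem, the transportation problem has a feasible solution $x'$ within the support of $x$. One maximum flow finds it.

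To see that $x'$ is optimal, take a simple cycle in its residual graph, with forward edges $E^+$ and backward edges $E^-$. The edges of $E^-$ lie in the support of $x$. Multiply the optimality inequalities of the buyers on the cycle. The factors $w_j$ cancel, leaving
\[
\prod_{E^-}(1+\varepsilon c_{ij})\le\prod_{E^+}(1+\varepsilon c_{ij}).
\]
Using $t-t^2/2\le\ln(1+t)\le t$ for $t\ge0$, we get $c(E^-)-c(E^+)\le n\varepsilon\bar c^2/2<1$. By integrality, the cycle has nonnegative cost.
\end{proof}

Maximum flows can be computed in $O(nm)$ time~\cite{KRT,Orl13}. So for $m\ge n\log n$, an algorithm for the Arctic Auction or the linear Fisher market running in $o(nm\log n)$ time would improve on Orlin's bound~\cite{Orl93} for the transportation problem. To our knowledge, that bound is still the best strongly polynomial one in this range.

\end{document}
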